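\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\rk}{\operatorname{rk}}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{case}[theorem]{}
\numberwithin{equation}{theorem}

\title{Uniqueness of van Straten's quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex quintic threefold with isolated singularities and at least $130$ singular points is projectively equivalent to the quintic constructed by van Straten. The singularities are allowed to be of any type.
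\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

\begin{case}
Let $X\subset\PP^4$ be a complex hypersurface of degree $d$ with isolated singularities. A classical problem asks which such hypersurfaces have the most singular points. For nodal hypersurfaces of degrees $3$ and $4$ the answer is known. A cubic has at most $10$ nodes, and only the Segre cubic has $10$. A quartic has at most $45$ nodes by Varchenko's spectral bound \cite{Va}, and de Jong, Shepherd-Barron and Van de Ven \cite{JSV} proved that only the Burkhardt quartic has $45$.
\end{case}

\begin{case}
For $d=5$ the spectral bound is $135$. Quintics with $125$ and $126$ nodes were found by Schoen \cite{Scho} and Hirzebruch \cite{Hi}. In 1993 van Straten \cite{vS1} showed that the quintic
\begin{equation}\label{eq-M}
M=\{\sigma_1=\sigma_5+\sigma_2\sigma_3=0\}\subset\PP^4\subset\PP^5
\end{equation}
has exactly $130$ singular points, all of them nodes. Here $\sigma_k$ are the elementary symmetric functions of six variables. We refer to \cite{SLS} and \cite{vS2} for accounts of the problem. The aim of this paper is to show that $M$ has the same place among quintics as the Segre cubic and the Burkhardt quartic have in their degrees.
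\end{case}

\begin{theorem}\label{main}
Let $X\subset\PP^4$ be a quintic hypersurface over $\CC$ with isolated singularities. If $X$ has at least $130$ singular points, then $X$ is projectively equivalent to $M$.
\end{theorem}

In particular, $130$ is the largest number of isolated singular points of arbitrary type on a quintic threefold, and it is reached only by nodes.

\begin{case}
The proof has two parts. In \S\ref{s-div} and \S\ref{s-exist} we show that $X$ contains a plane. The singular points force $\Cl(X)$ to be large, and this gives a divisor class which is concentrated at one node. In the absence of planes such a class violates an inequality of Khovanskii--Teissier type. In \S\ref{s-fib}--\S\ref{s-other} we study the pencil of quartic surfaces residual to a plane. Its reducible members divide the planes into three types. A plane of the first type determines the equation of $X$, and $X$ always contains such a plane.
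\end{case}

\begin{case}
Several of our tools have well-known precedents. The relation between singular points and Weil divisors given by Euler numbers goes back to Clemens \cite{Cl}; see also \cite{NS} and \cite[\S10]{Pr}. Prokhorov \cite{Pr} studies del Pezzo threefolds by embedding $\Cl(X)$ in the Picard lattice of a surface section, and treats separately those which contain planes. Lemma \ref{l-identity} uses the self-intersection formula as in \cite{AC}. Lemma \ref{l-KT} counts sections along a flag, as in the theory of Okounkov bodies (cf.\ \cite{JL}). Euler numbers were applied to reducible members of plane pencils in \cite{LY}.
\end{case}

\section{Preliminaries.}

\begin{case}{\bf Notation.}
Cohomology of topological spaces has rational coefficients unless stated otherwise. Until the end of \S\ref{s-other}, $X\subset\PP^4$ is a quintic with isolated singularities and with $s\ge130$ singular points. Further,
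\begin{itemize}
\item[] $\delta$ is the number of nodes of $X$;
\item[] $H$ is the hyperplane class, or any pull-back of it;
\item[] $S\subset X$ is a very general hyperplane section, so $K_S=H$;
\item[] $\Eu$ is the topological Euler number;
\item[] $\omega$ is a primitive cube root of unity.
\end{itemize}
The finite set $\Sing X$ is cut out by quartics. Hence a curve of degree $k$ contains at most $4k$ singular points of $X$.
\end{case}

\begin{case}{\bf The spectrum (see \cite{vS2}).}
The spectrum of an isolated hypersurface singularity in $\CC^4$ is a multiset of rational numbers, symmetric about $2$. For a semi-quasihomogeneous singularity with weights $1/a_i$, where the $a_i$ are integers, it consists of the sums $\sum k_i/a_i$ with $0<k_i<a_i$. We use two theorems.
\begin{enumerate}
\item If a singularity deforms to another one, then the first has at least as many spectral numbers in any interval $(\alpha,\alpha+1]$ as the second \cite{St}.
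\item The singular points of $X$ together have at most as many spectral numbers in any interval $(\alpha,\alpha+1)$ as $x_1^5+\dots+x_4^5$ \cite{Va}. For the interval $(\frac65,\frac{11}5)$ this number is $135$.
\end{enumerate}
\end{case}

\begin{lemma}
All singular points of $X$ are cDV. In particular, they are terminal, rational and of multiplicity $2$.
\end{lemma}

\begin{proof}
Every singular point deforms to a node. So it has a spectral number in $(\frac32,\frac52]$, and by symmetry one in $[\frac32,2]$.

Suppose that some point is not cDV. Then in suitable coordinates every monomial of a local equation has weight $\ge1$ for the weights $1/a_i$, where $(a_i)$ is $(3,3,3,3)$, $(2,4,4,4)$ or $(2,3,6,6)$; see \cite[\S4]{Re}, \cite[\S5.3]{KM}. Adding a small multiple of $\sum x_i^{a_i}$ gives a semi-quasihomogeneous singularity with $14$, $22$ or $40$ spectral numbers in $(\frac32,\frac52]$. So our point has at least $7$ spectral numbers in $[\frac32,2]$. This is impossible, since $129+7>135$.
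\end{proof}

\begin{case}{\bf Links.}\label{links}
For an isolated threefold hypersurface singularity $P$, let $\mu_P$ be the Milnor number, let $L_P$ be the link, and put $r_P:=b_2(L_P)$. The link is simply connected, and $r_P$ is the corank of the skew intersection form on the Milnor lattice. For a node $\mu_P=r_P=1$. In all other cases the form is non-zero, so $\mu_P-r_P\ge2$. Thus $\mu_P+r_P\ge2$, with equality only for the types $A_1$ and $A_2$. A point of type $A_2$ is factorial and has $r_P=0$. Comparison with a smooth quintic gives
\begin{equation}\label{eq-EuX}
\Eu(X)=-200+\sum\mu_P .
\end{equation}
If $W$ is a threefold with such singularities and $W^\circ$ is its smooth locus, there is an exact sequence
\begin{equation}\label{eq-link}
0\to H^2(W)\to H^2(W^\circ)\to\bigoplus_{P\in\Sing W}H^2(L_P)\to H^3(W).
\end{equation}
\end{case}

\section{Generalities on Weil divisors}\label{s-div}

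\begin{case}
The restriction $\Cl(X)\to\Pic(S)$ is injective; this holds for a general hyperplane section of any normal projective threefold \cite[Th.~1]{RS}. For $D,D'\in\Pic(S)_\RR$ put $\deg D:=D\cdot H$ and
\[
Q(D,D'):=\deg D\,\deg D'-5\,D\cdot D',\qquad Q(D):=Q(D,D).
\]
By the Hodge index theorem $Q$ is positive semidefinite with kernel $\RR H$. Let $\Lambda\subset\Cl(X)_\QQ$ be the space of classes of degree $0$. Let $V\subset\Lambda$ consist of the classes which are $\QQ$-Cartier outside the nodes.

Let $X'\to X$ be the blowup of all nodes. Over a node $P$ we have a quadric $E_P$ with two families of lines $a_P$, $b_P$. For $D\in\Cl(X)_\QQ$ with a lift $D'$ to $X'$, put
\[
m_P(D):=D'\cdot(a_P-b_P).
\]
This does not depend on the lift, and $m_P(H)=0$.
\end{case}

\begin{lemma}\label{l-dim}
We have $\dim V\ge s-101$. In particular, $\rk\Cl(X)\ge30$.
\end{lemma}

\begin{proof}
Write $b_i=b_i(X')$, and let $\sum'$ denote summation over $\Sing X'$. We have $H^i(\OO_{X'})=H^i(\OO_X)$, so $\rk\Pic(X')=b_2$. For a projective variety with rational singularities the map $H^3(X',\CC)\to H^3(\OO_{X'})$ is surjective \cite[Th.~12.3]{Ko}, so $b_3\ge1$. By duality $b_4=b_2(X'^\circ)$, which is at most $b_2+\sum'r_P$ by \eqref{eq-link}. Hence
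\[
\textstyle -200+4\delta+\sum'\mu_P=\Eu(X')\le1+2b_2+\sum'r_P .
\]
Since $\sum'(\mu_P-r_P)\ge2(s-\delta)$, we get $b_2\ge s+\delta-100$. Finally, $\dim V=b_2-\delta-1$.
\end{proof}

\begin{lemma}\label{l-identity}
If $D\in V$ and $T\in\Cl(X)_\QQ$, then
\[
Q(D,T)=\sum_{P\ \mathrm{node}}m_P(D)\,m_P(T).
\]
\end{lemma}

\begin{proof}
Lift $D$ to a $\QQ$-Cartier class $D'$ on $X'$ with $D'\cdot E_P^2=0$ for all $P$. The threefold $X'$ is a divisor in the blowup $\PP'$ of $\PP^4$ at the nodes, with normal bundle $5H-2\sum E_P$. The space $H^4(\PP')$ is spanned by $H^2$ and the squares of the exceptional divisors. So the cycle $D'$ is homologous to zero in $\PP'$.

We may assume that $T$ is a prime divisor; let $T'$ be its proper transform. Write a multiple of $D'$ as a difference of general very ample divisors and intersect with $T'$ in $\PP'$. The excess intersection formula \cite[Th.~6.3]{Fu} gives
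\[
\textstyle\bigl(5H-2\sum E_P\bigr)\cdot D'\cdot T'=0\quad\text{on }X'.
\]
Here $5H\cdot D'\cdot T'=-Q(D,T)$. Since $D'\cdot a_P=-D'\cdot b_P=\frac12m_P(D)$, we also have $2E_P\cdot D'\cdot T'=-m_P(D)m_P(T)$.
\end{proof}

\begin{corollary}\label{c-D}
Put $q_0:=29/130$. There are distinct nodes $P_1,\dots,P_n$, $n\le130$, and a class $D\in\Lambda$ such that, with $m_i:=m_{P_i}$,
\begin{enumerate}
\item $Q(D,T)=m_1(T)$ for all $T\in\Cl(X)_\QQ$;
\item $Q(D)\ge q_0$ and $\sum_{i=1}^nm_i(D)^2\ge q_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $n=\min(\delta,130)$ nodes. Let $V_0\subset V$ be the subspace on which $m_P$ vanishes for all other nodes. Then $\dim V_0\ge29$ by Lemma \ref{l-dim}. Let $D_i\in\Lambda$ be the class with $Q(D_i,\cdot)=m_i$, and let $\bar D_i$ be its orthogonal projection to $V_0$. On $V_0$ we have $Q=\sum m_i^2$. Taking traces, we get $\sum Q(\bar D_i)=\dim V_0$. So we may assume that $Q(\bar D_1)\ge q_0$.

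Put $D:=D_1$. Then $Q(D)\ge Q(\bar D_1)$. By Lemma \ref{l-identity} and the Cauchy--Schwarz inequality,
\[
Q(\bar D_1)^2=Q(\bar D_1,D)^2\le Q(\bar D_1)\sum m_i(D)^2 .\qedhere
\]
\end{proof}

For nef divisors the next lemma is the Khovanskii--Teissier inequality. We need it under weaker assumptions.

\begin{lemma}\label{l-KT}
Let $\pi:\tilde X\to X$ be a projective resolution which is an isomorphism over the smooth locus. Let $B$ be a $\pi$-nef $\RR$-divisor on $\tilde X$ whose restriction to $S$ is nef. Then
\[
(B^3)\,(B\cdot H^2)\le(B^2\cdot H)^2 .
\]
\end{lemma}

\begin{proof}
By continuity and homogeneity we may assume that $B$ is integral and $\pi$-ample, and that $B|_S$ is very ample. Let $k\gg0$. For $j\ge1$ we have $H^1(S,kB+jH)=0$ by Kodaira vanishing. Hence $H^2(\tilde X,kB)$ embeds in $H^2(\tilde X,kB+jH)$ for all $j\ge1$. The latter group vanishes for $j\gg0$, by relative Serre vanishing and Serre vanishing on $X$. Therefore
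\[
h^0(kB)\ge\chi(kB)=\tfrac16B^3k^3+O(k^2).
\]
Take a smooth curve $Z\subset S$ of class $B|_S$, and put $b=B^2\cdot H$, $c=B\cdot H^2$. Filtering sections by their orders along $S$ and then along $Z$, we get
\[
h^0(kB)\le\sum_{i,j\ge0}h^0\bigl(Z,(k-j)B-iH\bigr)
\le\sum_{i,j\ge0}\max\bigl(0,(k-j)b-ic+1\bigr).
\]
The last sum equals $\frac{b^2}{6c}k^3+O(k^2)$.
\end{proof}

\begin{proposition}\label{p-cubic}
Let $0\ne D\in\Lambda$ and $q=Q(D)$. Let $\sigma>0$ be such that $|Q(D,\Gamma)|\le\sigma\sqrt q\,\deg\Gamma$ for every integral curve $\Gamma\subset S$. Then
\[
\sum_{P\ \mathrm{node}}|m_P(D)|^3\le\frac2{25}\Bigl(\sigma+\frac1\sigma\Bigr)q^{3/2}.
\]
\end{proposition}

\begin{proof}
The divisorial algebra of a Weil divisor on a canonical threefold is finitely generated \cite[Th.~6.1]{Ka}. So there are small projective morphisms $X_\pm\to X$ on which $\pm D$ becomes $\QQ$-Cartier and relatively ample. Choose $\pi:\tilde X\to X$ as in Lemma \ref{l-KT} dominating both, and let $D_\pm$ be the pull-back of $\pm D$ from $X_\pm$.

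Write $D_++D_-=-F$ with $F$ exceptional. By the negativity lemma $F$ is effective. Its image in $X_\pm$ has dimension $\le1$, so $F\cdot D_\pm^2=0$. Hence
\[
D_+^3+D_-^3=-F\cdot(D_+^2-D_+\cdot D_-+D_-^2)=F\cdot D_+\cdot D_- .
\]
Each component of $F$ contributes a non-negative amount, because $D_\pm$ are $\pi$-nef. The contribution of a node $P$ can be computed on its blowup. Put $m=|m_P(D)|$. There $F=mE_P$, and $D_\pm|_{E_P}$ have bidegrees $(m,0)$ and $(0,m)$. Thus
\[
\textstyle D_+^3+D_-^3\ge\sum|m_P(D)|^3 .
\]
Put $c=\sigma\sqrt q/5$. By assumption $B=cH+D_\pm$ is nef on $S$. We have
\[
B\cdot H^2=5c,\qquad B^2\cdot H=5c^2-\tfrac15q,\qquad B^3=5c^3-\tfrac35cq+D_\pm^3 .
\]
Now Lemma \ref{l-KT} gives $D_\pm^3\le\frac1{25}(\sigma+\sigma^{-1})q^{3/2}$.
\end{proof}

\section{Existence of a plane}\label{s-exist}

\begin{lemma}\label{l-surface}
Assume that $X$ contains no planes. Then $|m_P(T)|\le\frac35\deg T$ for every node $P$ and every prime divisor $T\subset X$.
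\end{lemma}

\begin{proof}
Blow up $P$. Let $E$ be the exceptional quadric and $T'$ the proper transform of $T$. If the curve $T'\cap E$ has bidegree $(\alpha,\beta)$, then $|m_P(T)|=|\alpha-\beta|$. The projection from $P$ is the morphism $\varphi$ given by $|H-E|$. It identifies $E$ with a quadric $\Sigma\subset\PP^3$. Let $K\subset\PP^4$ be the cone over $\Sigma$ with vertex $P$.

Suppose that $T\not\subset K$. The divisor $\varphi^*\Sigma$ contains $E$ and does not contain $T'$. By the projection formula, $\Sigma\cdot\varphi_*T'\ge\varphi_*(E\cdot T')$ as cycles. The degree of $\varphi_*T'$ is $(H-E)^2\cdot T'=\deg T-\alpha-\beta$. So $\max(\alpha,\beta)\le\deg T-\alpha-\beta$, and $|\alpha-\beta|\le\frac12\deg T$.

Suppose that $T\subset K$. The group $\Cl(K)$ has a basis given by the two families of planes. If $T$ has class $(a,b)$, then $\deg T=a+b$ and $|\alpha-\beta|=|a-b|$. Every prime divisor on $K$ other than a plane has $a,b\ge1$. The class of $X\cap K$ is $(5,5)$. Hence either $(a,b)=(5,5)$ or $1\le a,b\le4$. In both cases $|a-b|\le\frac35(a+b)$.
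\end{proof}

\begin{lemma}\label{l-curve}
Every integral curve $\Gamma\subset S$ with $p_a(\Gamma)\le1$ is the restriction of a prime divisor on $X$.
\end{lemma}

\begin{proof}
Consider pairs $(\Gamma',S')$, where $S'$ is a smooth hyperplane section and $\Gamma'\subset S'$ is an integral curve with $p_a\le1$. They form countably many irreducible families. As $S$ is very general, we need only consider a family which dominates the space of hyperplanes.

Let $(\Gamma',S')$ be a general member of it, and let $N$ be the normal bundle of $\Gamma'$ in $X$. By generic smoothness, the image of $H^0(N)\to H^0(\OO_{\Gamma'}(H))$ contains the restrictions of all linear forms. If the curves of the family covered a dense subset of $X$, then $N$ would be generically generated by sections. Since $\det N=\omega_{\Gamma'}$ has degree $\le0$, this would force $p_a=1$ and $N\simeq\OO^2$. Then $h^0(N)=2$, which is impossible because $\Gamma'$ spans at least a plane.

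So the curves of each family sweep out a surface. A very general $S$ meets each of these surfaces in an integral curve, and $\Gamma$ is one of these curves.
\end{proof}

\begin{proposition}\label{p-plane}
The quintic $X$ contains a plane.
\end{proposition}

\begin{proof}
Suppose not. Take $D$ as in Corollary \ref{c-D}, and put $q=Q(D)=m_1(D)$. We claim that Proposition \ref{p-cubic} applies with $\sigma=\sqrt{13/8}$.

Let $\Gamma\subset S$ be an integral curve of degree $k$. If $p_a(\Gamma)\ge2$, then $\Gamma^2\ge2-k$ by adjunction. So
\[
Q(\Gamma)\le k^2+5k-10=\tfrac{13}8k^2-\tfrac58(k-4)^2,
\]
and $|Q(D,\Gamma)|\le\sigma\sqrt q\,k$ by the Cauchy--Schwarz inequality. If $p_a(\Gamma)\le1$, then $|Q(D,\Gamma)|\le\frac35k$ by Lemmas \ref{l-curve} and \ref{l-surface}. This suffices, because $\sigma^2q\ge\frac{29}{80}>\frac9{25}$. The claim follows, and so
\[
q^{-3/2}\sum|m_i(D)|^3\le\frac{42}{25\sqrt{104}}<0.165 .
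\]

On the other hand, $\sum_{i=2}^nm_i(D)^2\ge q_0-q^2$ and $n-1\le129$. By the power mean inequality,
\[
q^{-3/2}\sum|m_i(D)|^3\ge\psi(q):=q^{3/2}+\frac{\max(q_0/q-q,\,0)^{3/2}}{\sqrt{129}} .
\]
The function $\psi$ is convex for $q>0$, and
\[
\tfrac23\psi'(q_0)=\sqrt{q_0}-\Bigl(1+\frac1{q_0}\Bigr)\sqrt{\frac{1-q_0}{129}}>0.47-0.43>0 .
\]
Therefore
\[
\psi(q)\ge\psi(q_0)=\Bigl(\frac{29}{130}\Bigr)^{3/2}+\frac{(101/130)^{3/2}}{\sqrt{129}}>0.1053+0.0602>0.165,
\]
a contradiction.
\end{proof}

\section{The fibration defined by a plane}\label{s-fib}

\begin{case}
Let $\Pi\subset X$ be a plane. Choose coordinates $(u_0,u_1,x_1,x_2,x_3)$ with $\Pi=\{u_0=u_1=0\}$. Write the equation of $X$ as
\[
G_0(u;x)+\dots+G_4(u;x)=0,
\]
where $G_k$ has bidegree $(k+1,4-k)$. For $t\in\PP^1$ the substitution $u=vt$ defines a hyperplane containing $\Pi$. It meets $X$ in $\Pi$ and a quartic surface $Y_t$. Put
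\[
\textstyle Y_t=\bigl\{\sum v^kG_k(t;x)=0\bigr\},\qquad C_t:=Y_t\cap\Pi=\{G_0(t;x)=0\}.
\]
The base locus of the pencil $\{C_t\}$ is $\Pi\cap\Sing X$. So it consists of $b\le16$ points.

The $Y_t$ are the fibers of $f:Y\to\PP^1$, where $Y$ is the proper transform of $X$ in the blowup of $\PP^4$ along $\Pi$. The morphism $Y\to X$ replaces each base point by a copy of $\PP^1$ and is an isomorphism elsewhere. So $Y$ has terminal hypersurface singularities, $K_Y=0$, and a general $Y_t$ is a smooth K3 surface. All fibers are reduced, since a multiple component would contain a curve of singular points of $Y$.

Let $n_t$ be the number of components of $Y_t$, and put
\[
\varepsilon_t:=\Eu(Y_t)-24+\sum_{P\in Y_t\cap\Sing Y}r_P .
\]
Let $P$ be a base point. Applying \eqref{eq-link} to a neighborhood of the curve over $P$, we get $r_P=1+\sum r_{P'}$, where $P'$ runs over the singular points of $Y$ on this curve. Also $\Eu(Y)=\Eu(X)+b$. Together with \eqref{eq-EuX} this gives
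\begin{equation}\label{eq-sum}
\sum_t\varepsilon_t=\sum_{P\in\Sing X}(\mu_P+r_P)-248\ge12 .
\end{equation}
\end{case}

\begin{lemma}\label{l-eps}
We have $\varepsilon_t\le\max(0,2n_t-4)$.
\end{lemma}

\begin{proof}
Let $t$ be a local coordinate, and consider the fiber $Y_0$. Let $U$ be the preimage of a small disc; it retracts onto $Y_0$. Let $\iota\le22$ be the dimension of the space of local monodromy invariants in $H^2(Y_t)$. By the Wang sequence $b_2(U\setminus Y_0)=\iota$. The kernel of $H^2(U^\circ)\to H^2(U\setminus Y_0)$ is spanned by the classes of the components of $Y_0$, and their sum is zero. So \eqref{eq-link} gives
\[
\textstyle b_2(Y_0)-b_3(Y_0)+\sum r_P\le b_2(U^\circ)\le n_0-1+\iota .
\]
As $b_4(Y_0)=n_0$, we obtain $\varepsilon_0\le2n_0+\iota-24$. It remains to show that $Y_0$ is irreducible when $\iota\ge21$.

In this case the monodromy is the identity or a reflection. After the base change $t=\tau^2$ it is trivial, so the period map extends holomorphically to $\tau=0$ \cite[Cor.~4.11]{Schm}. The real and imaginary parts of the limit period $\eta$ span a plane. Hence there is an invariant class $\gamma$ with $\eta\cdot\gamma\ne0$.

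Write a generator of $\omega_Y$ as $\theta_t\wedge dt$. Then $g(t)=\theta_t\cdot\gamma$ is a single-valued holomorphic function on the punctured disc. Near $0$ the ratio of $\int_{Y_t}\theta_t\wedge\bar\theta_t$ to $|g(t)|^2$ lies between two positive constants. The singularities of $Y$ are canonical, so $Y$ has finite volume. Thus $g$ is square integrable, hence bounded. By Fatou's lemma $\theta_0$ is square integrable on the smooth locus of $Y_0$. So it extends to a non-zero holomorphic $2$-form on a resolution of each component. Surfaces of degree $\le3$ in $\PP^3$ have no such forms.
\end{proof}

\begin{lemma}
A general curve $C_t$ is smooth.
\end{lemma}

\begin{proof}
Otherwise all $C_t$ are singular at some base point, say $P=(0:0:1)$. The quadratic part of the equation of $X$ at $P$ is then the binary form $G_1(u;P)$, which is non-zero. So $\mu_P\ge4$ and $r_P\ge1$, and \eqref{eq-sum} gives $\sum\varepsilon_t\ge15$.

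For all but at most two values of $t$ we have $G_1(t;P)\ne0$, so $Y_t$ is smooth at $P$. For such $t$ only one component of $Y_t$ contains $P$, and its trace on $\Pi$ is singular at $P$. Hence $n_t\le3$. If $n_t=3$, then $C_t$ consists of a conic $q_t(x_1,x_2)=0$ and two lines not through $P$.

Suppose that such a member exists. Write generators of the pencil as $A=\sum_{k=2}^4A_kx_3^{4-k}$ and $B=\sum_{k=2}^4B_kx_3^{4-k}$, where $A_k,B_k$ are forms in $x_1,x_2$. The minors $A_jB_k-A_kB_j$ are not all zero. Indeed, otherwise $A/B$ would not depend on $x_3$, and then neither would the coprime forms $A$ and $B$. The forms $q_t$ are pairwise coprime and divide these minors, which have degree $\le7$. So there are at most three of them. Now Lemma \ref{l-eps} gives $\sum\varepsilon_t\le2\cdot4+3\cdot2=14$, a contradiction.
\end{proof}

\begin{case}
If the components of $Y_t$ have degrees $d_i$, put $\ell_t:=\sum_{i<j}d_id_j$. For reducible fibers with degrees $(1,3)$, $(2,2)$, $(1,1,2)$, $(1,1,1,1)$ this number is $3$, $4$, $5$, $6$, respectively. Put $\ell:=\sum_t\ell_t$.
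\end{case}

\begin{lemma}\label{l-27}
We have $\ell\le11+b\le27$. If $\ell\ge26$, then after a substitution $x_i\mapsto x_i+\lambda_i(u)$, with $\lambda_i$ linear, the equation of each component of each $Y_t$ has no term of degree $1$ in $v$. In particular, every fiber with $n_t=4$ is then a cone.
\end{lemma}

\begin{proof}
The total space of the pencil $\{C_t\}$ has Euler number $3+b$. So $\sum(\Eu(C_t)+4)=11+b$. If $C_t$ is reduced, then $\Eu(C_t)+4$ is the sum of its Milnor numbers. This is at least the sum of its $\delta$-invariants, hence at least $\ell_t$. If $C_t$ is not reduced, then $\Eu(C_t)+4\ge6\ge\ell_t$, and $b\le12$. This proves the first assertion.

Let $\ell\ge26$. Then all $C_t$ are reduced. So the three derivatives $\partial_iG_0=\partial G_0/\partial x_i$, of bidegree $(1,3)$, define a complete intersection $Z\subset\PP^1\times\PP^2$ of length $27$. For $k=4,5$ its Koszul complex gives an isomorphism
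\begin{equation}\label{eq-Koszul}
H^0(\OO(1,k-3))^3\xrightarrow{\ \sim\ }H^0(I_Z(2,k)),
\end{equation}
because $\OO(0,k-6)$ and $\OO(-1,k-9)$ have no cohomology.

Fix $t$ and write the equations of the components of $Y_t$ as $c_i+v\phi_i+\cdots$. Then
\begin{equation}\label{eq-G1}
\textstyle G_0(t;x)=\prod_ic_i,\qquad G_1(t;x)=\sum_i\phi_i\prod_{j\ne i}c_j .
\end{equation}
The products $\prod_{j\ne i}c_j$ define a subscheme of length $\ell_t$ in $\{t\}\times\PP^2$. It lies in $Z$, and $G_1$ vanishes on it. So $G_1$ vanishes on a subscheme of $Z$ of colength $\le1$. Hence there are independent linear forms $y_1(x),y_2(x)$ such that $y_1G_1$ and $y_2G_1$ vanish on $Z$.

By \eqref{eq-Koszul} we have $y_jG_1=\sum_iw_{ji}\,\partial_iG_0$ and $y_2w_{1i}=y_1w_{2i}$. So $w_{ji}=-y_j\lambda_i(t)$ for some linear forms $\lambda_i$, and $G_1=-\sum\lambda_i\,\partial_iG_0$. The corresponding substitution makes $G_1=0$. The $c_i$ are pairwise coprime and $\deg\phi_i<\deg c_i$, so \eqref{eq-G1} now gives $\phi_i=0$.
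\end{proof}

\begin{case}{\bf Definition.}
Let $N_k$ be the number of fibers with $n_t=k$. The pair $(N_4,N_3)$ is called the \emph{type} of $\Pi$.
\end{case}

\begin{proposition}\label{p-types}
The type of $\Pi$ is $(2,3)$, $(3,0)$ or $(2,2)$. In the last two cases:
\begin{enumerate}
\item all singular points of $X$ are of type $A_1$ or $A_2$, those on $\Pi$ are nodes, and $b=16$;
\item $\varepsilon_t=\max(0,2n_t-4)$ for all $t$;
\item every fiber with $n_t=4$ consists of four planes without a common point, and $\ell\le25$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq-sum} and Lemmas \ref{l-eps} and \ref{l-27},
\[
12\le\sum\varepsilon_t\le4N_4+2N_3,\qquad6N_4+5N_3\le27 .
\]
If $N_4\ge3$, then the type is $(3,0)$ by Lemma \ref{l-A}(i). Otherwise it is $(2,3)$, $(2,2)$ or $(1,4)$.

Assume that the type is not $(2,3)$. Then $4N_4+2N_3=12$. This gives (ii), and also $\mu_P+r_P=2$ for all $P$. A base point has $r_P\ge1$, so it is a node. At a node the members of the pencil meet transversally, and $Y$ is smooth over it. This proves (i).

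Suppose that $Y_t$ is a cone over four lines. Then $\Sing Y_t$ consists of $6$, $4$ or $1$ lines, and $\Eu(Y_t)=3$, $4$ or $6$, respectively. The nodes of $Y$ on $Y_t$ lie on these lines, at most four on each. So $\varepsilon_t\le3$, contrary to (ii). Now $\ell\le25$ by Lemma \ref{l-27}. This proves (iii) and excludes the type $(1,4)$.
\end{proof}

\section{Planes of type $(2,3)$}

\begin{theorem}\label{t-23}
If $X$ contains a plane of type $(2,3)$, then $X$ is projectively equivalent to $M$.
\end{theorem}

\begin{proof}
Here $\ell=27$ and $b=16$. Replace $u_0,u_1$ by linear forms $a_1,a_2,a_3$ with $\sum a_i=0$, and put
\[
I:=a_1^2+a_1a_2+a_2^2,\qquad J:=a_1a_2a_3 .
\]
The form $I$ is symmetric in the $a_i$. Below $\{i,j,k\}=\{1,2,3\}$. By Lemmas \ref{l-B} and \ref{l-27} we may assume that
\[
\textstyle G_0=\sum_ia_i(x_i^4-2x_j^2x_k^2),\qquad G_1=0 .
\]
The equations of the two fibers over $I=0$ do not involve $v$. The fiber over $a_i=0$ has the form
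\[
(x_j^2-x_k^2)(x_j^2+x_k^2+2x_i^2+\mathrm{const}\cdot v^2)=0 .
\]
So $G_3$ and $G_4$ are divisible by $IJ$, whence $G_3=0$. The form $G_2$ is divisible by $I$. The quotient is linear in $a$ and is proportional to $x_j^2-x_k^2$ when $a_i=0$, so it is a multiple of $\sum a_ix_i^2$. Thus the equation of $X$ is
\begin{equation}\label{eq-F}
\textstyle\sum_ia_i(x_i^4-2x_j^2x_k^2)+2\alpha I\sum_ia_ix_i^2+\beta IJ=0
\end{equation}
for some constants $\alpha$, $\beta$.

The singular loci of the five reducible fibers are curves of degrees $6,6,5,5,5$. So the five corresponding hyperplanes contain at most $16+4\cdot27=124$ singular points of $X$. Hence $X$ has a singular point $P$ with $IJ\ne0$.

The equation of a fiber is a quadratic form in $x_1^2,x_2^2,x_3^2,v^2$ with matrix
\[
\begin{pmatrix}
a_1&-a_3&-a_2&\alpha Ia_1\\
-a_3&a_2&-a_1&\alpha Ia_2\\
-a_2&-a_1&a_3&\alpha Ia_3\\
\alpha Ia_1&\alpha Ia_2&\alpha Ia_3&\beta IJ
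\end{pmatrix}.
\]
At a singular point of the fiber, the principal minor indexed by the non-zero coordinates vanishes. Conversely, the fiber is singular if some principal minor vanishes. The minors are as follows:
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c}
\text{variables }x&\text{without }v&\text{with }v\\ \hline
\text{none}&&\beta IJ\\
x_i&a_i&a_i^2I(\beta a_ja_k-\alpha^2I)\\
x_i,x_j&-I&-(\beta+\alpha^2)I^2J\\
x_1,x_2,x_3&-4J&-4\beta IJ^2
\end{array}
\]
A general fiber is smooth, so $\beta\ne0$ and $\beta\ne-\alpha^2$. Hence at $P$ we have $x_j=x_k=0$, $x_i\ne0$ and $\beta a_ja_k=\alpha^2I$ for some $i$. In particular $\alpha\ne0$, and after rescaling $a$ we may take $\alpha=1$.

On the plane $x_j=x_k=0$ the equation \eqref{eq-F} reads
\[
a_i\Bigl((x_i^2+I)^2-I\bigl(a_j^2+(1-\beta)a_ja_k+a_k^2\bigr)\Bigr)=0 .
\]
This curve is singular at $P$, where $a_ix_iI\ne0$. So $x_i^2+I=0$ at $P$, and $a_j^2+(1-\beta)a_ja_k+a_k^2$ has a double root. As $\beta\ne-1$, we get $\beta=3$.

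Finally, substitute the six forms $a_i\pm x_i$ for the variables in \eqref{eq-M}. Then $\sigma_1=0$, and $\sigma_5+\sigma_2\sigma_3$ becomes $-2$ times the left side of \eqref{eq-F} with $(\alpha,\beta)=(1,3)$.
\end{proof}

\section{Planes of types $(3,0)$ and $(2,2)$}\label{s-other}

\begin{case}
We now complete the proof of Theorem \ref{main}. By Theorem \ref{t-23} it is enough to derive a contradiction from the following assumption, which we make throughout this section: \emph{$X$ contains no plane of type $(2,3)$.} Thus (i)--(iii) of Proposition \ref{p-types} hold for every plane on $X$.

We use the following facts on semistable degenerations of K3 surfaces with trivial canonical class \cite{Ku}, \cite[\S1]{FS}. The monodromy on $H^2$ is unipotent; let $\mathcal N$ be its logarithm. If the special fiber has a triple point, then $\mathcal N^2\ne0$. If it consists of two rational surfaces meeting along a smooth elliptic curve, then $\mathcal N\ne0$ and $\mathcal N^2=0$. In the second case the image of $\mathcal N$ is a totally isotropic plane.
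\end{case}

\begin{lemma}\label{l-two}
If $\Pi$ has type $(3,0)$, then $N_2\ge2$.
\end{lemma}

\begin{proof}
Let $\rho$ be the Picard rank of the generic fiber of $f$. By Lemma \ref{l-dim},
\[
30\le\rk\Cl(Y)\le\rho+1+\sum(n_t-1)=\rho+10+N_2 .
\]
The orthogonal complement $\Theta$ of this Picard group in the second cohomology of a smooth fiber has signature $(2,20-\rho)$. Local monodromies act trivially on $\Theta^\perp$.

A fiber with $n_t=4$ is a tetrahedron with $\varepsilon_t=4$. So it contains $24$ nodes of $Y$: four on each edge and none at a vertex. A small analytic resolution of them gives a semistable fiber with triple points. Hence $\Theta$ has a non-trivial unipotent isometry and is not definite. Thus $\rho\le19$ and $N_2\ge1$.

Let $Y_0=S_1\cup S_2$ be a fiber with two components, and put $\Gamma=S_1\cap S_2$. Near this fiber $Y$ is given by $s_1s_2=tg$, where $g$ is a quartic form depending on $t$. The points of $\Gamma\cap\{g=0\}$ are non-factorial singular points of $Y$. So they are nodes, and $s_1,s_2,t,g$ are local coordinates at each of them. Hence $\Gamma$ is reduced and contains exactly $4\deg\Gamma$ nodes of $Y$.

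Let $\nu_i$ be the number of nodes of $Y$ on $S_i\setminus\Gamma$. Let $e_i\in\{3,4,9\}$ be the Euler number of a smooth surface of degree $\deg S_i$. Since $e_1+e_2+4\deg\Gamma=24$, we have
\[
0=\varepsilon_0=-\Eu(\Gamma)+\sum_i\bigl(\Eu(S_i)+\nu_i-e_i\bigr).
\]
The curve $\Gamma$ has arithmetic genus $1$, so $\Eu(\Gamma)\ge0$, with equality only if $\Gamma$ is smooth. If $S_i$ is normal, then $e_i-\Eu(S_i)$ is the sum of its Milnor numbers, which is at least $\nu_i$. If $S_i$ is a non-normal cubic, then it is singular along a line, and $\Eu(S_i)+\nu_i\le4+4<9$.

It follows that $\Gamma$ is smooth, and that every singular point of $S_i$ is a node of both $S_i$ and $Y$. A small resolution turns $Y_0$ into two smooth rational surfaces meeting transversally along $\Gamma$. So $\Theta$ contains a totally isotropic plane. Thus $\rho\le18$ and $N_2\ge2$.
\end{proof}

\begin{lemma}
Every plane on $X$ has type $(2,2)$.
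\end{lemma}

\begin{proof}
Suppose that $\Pi$ has type $(3,0)$. By Lemma \ref{l-two} there are two fibers with $n_t=2$. Since $\ell\le25$, one of them contains a plane. By Lemma \ref{l-A}(ii) so does the other. By Lemma \ref{l-A}(iii), three planes of a fiber with $n_t=4$ meet at a point of $\Pi$. Let $\Pi'$ be the fourth plane of this fiber. In the same hyperplane, the surface residual to $\Pi'$ consists of four planes with a common point. This contradicts Proposition \ref{p-types}(iii) for $\Pi'$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}}]
By Proposition \ref{p-plane} there are planes on $X$. We count them.

Planes through a node $P$ give lines on the quadric $E_P$. Two of these planes meet in a line if and only if they belong to different rulings. Consider the hyperplane sections through $P$ which consist of five planes. Each contains exactly one plane through $P$ from each ruling, and each plane lies in exactly two such sections. So the two rulings contain the same number of planes; call it $\beta(P)$.

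Fix a plane $\Pi$, and let $k$ be the number of planes meeting it in a line. These are the planes contained in the fibers $Y_t$. The four fibers with $n_t\ge3$ contain $12$ planes and contribute $22$ to $\ell$. As $\ell\le25$, we have $k=12$ or $13$. Each of the $k$ lines contains four base points, and $\beta(P)$ of the lines pass through a base point $P$. Every other plane meets $\Pi$ in one point, which must be singular on $X$. So the number of planes on $X$ is
\[
1+k+\sum_{P\in\Pi\cap\Sing X}(\beta(P)-1)=5k-15 .
\]
In particular, $k$ does not depend on $\Pi$.

Each base point lies on two of the lines coming from the fibers with $n_t=4$. The fibers with $n_t=3$ give the four sides of a quadrilateral, as in Lemma \ref{l-B}. If $k=12$, then $\beta(P)=4$ exactly at its four corners. If $k=13$, then the last line is a diagonal by Lemma \ref{l-B}, so $\beta(P)=4$ exactly at the two corners not on it.

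A node with $\beta(P)=4$ lies on exactly $8$ planes. So the number of such nodes on $X$ is $45\cdot4/8$ or $50\cdot2/8$. Neither is an integer.
\end{proof}

\section{Appendix: pencils of plane quartics}

In this section $\mathcal P$ is a pencil of plane quartics whose general member is smooth. We identify its members with their equations. Part (i) of the first lemma contains the known fact that there are no complex $(4,4)$-nets (see, e.g., \cite{GK}).

\begin{lemma}\label{l-A}
Suppose that three members $R,K,L$ of $\mathcal P$ are products of linear forms.
\begin{enumerate}
\item No other member is divisible by a product of two linear forms.
\item If a fourth member contains a line, then no fifth member is a product of two quadratic forms.
\item If a fourth and a fifth member both contain a line, then three lines of $R$ are concurrent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let a fourth member contain the line $z=0$. We scale $R,K,L$ so that they have the same restriction to it. This restriction has no multiple root, since otherwise $R$, $K$, and hence all members would be singular there. So we can write
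\[
\textstyle R=\prod_{i=1}^4u_i,\qquad K=\prod(u_i+z),\qquad L=\prod(u_i+c_iz)=(1-c)R+cK .
\]
Comparing the terms of first order along $z=0$, we get $c_i=c$. Add a common multiple of $z$ to all $u_i$ so that the three members become $\prod_i(v_i-\theta_jz)$, $j=1,2,3$, with $\sum\theta_j=0$.

Let $e_k$ be the elementary symmetric functions of the $v_i$. The linear relation above says that the second divided difference of $\prod(v_i-\theta z)$ at $\theta_1,\theta_2,\theta_3$ vanishes, that is,
\[
e_2-(\theta_1\theta_2+\theta_1\theta_3+\theta_2\theta_3)z^2=0 .
\]
As a quadratic form in five variables $v_1,\dots,v_4,z$, the left side vanishes on a three-dimensional subspace. So it is degenerate. The form $e_2$ in four variables is non-degenerate, so the coefficient of $z^2$ is zero. After rescaling $z$ we get $\{\theta_j\}=\{1,\omega,\omega^2\}$ and $e_2=0$. The last equality shows that the $v_i$ span a space of dimension $2$. Thus they are pairwise non-proportional forms in two variables $x,y$, and $\mathcal P$ consists of
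\begin{equation}\label{eq-normal}
C_\lambda=e_4-z^3e_1+\lambda z(z^3-e_3),\qquad C_\infty=z(z^3-e_3).
\end{equation}
The members $R,K,L$ correspond to $\lambda^3=1$.

We record two consequences. First, the four lines of $R$ are not concurrent: at a common point we would have $z\ne0$ and $e_2=6\theta_1^2z^2\ne0$. Second, $e_1\ne0$, because the conic $\{e_1=e_2=0\}\subset\PP^3$ contains no line. As $e_4/e_1$ is not a cube, $C_0$ is irreducible as a polynomial in $z$ over $\CC(x,y)$.

(i) If $z^3-e_3$ has a linear factor, then $e_3$ is a cube, and $C_\infty$ consists of concurrent lines. Apply this to the triple $K,L,C_\infty$ and the fourth member $R$. We find that the lines of $R$ are concurrent, a contradiction.

(ii) We may assume that $\lambda\ne0$. Suppose that
\[
C_\lambda=\lambda(z^2+pz+\kappa v_1v_2)(z^2+p'z+\kappa'v_3v_4),\qquad\lambda\kappa\kappa'=1,
\]
where $p,p'$ are linear forms in $x,y$. The coefficient of $z$ gives $p=-(v_1+v_2)/\kappa'$ and $p'=-(v_3+v_4)/\kappa$. The coefficient of $z^2$ then gives
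\[
\kappa v_1v_2+\kappa'v_3v_4+\lambda(v_1+v_2)(v_3+v_4)=0 .
\]
Subtracting $\lambda e_2=0$, we get $\kappa=\kappa'=\lambda$. So $\lambda^3=1$.

(iii) By \eqref{eq-normal}, any member other than $R,K,L$ which contains a line is fixed by the automorphism of $\mathcal P\simeq\PP^1$ permuting $R,K,L$ cyclically. So the fifth member is $C_0$. Its linear factor must divide $e_1$ and $e_4$. Thus we may assume that $v_1+v_2+v_3$ is a multiple of $v_4$. Put $w_\pm=v_1+\omega^{\pm1}v_2+\omega^{\mp1}v_3$. From $e_2=0$ we see that $w_+w_-$ is a multiple of $v_4^2$. If both $w_\pm$ were non-zero, then all $v_i$ would be proportional. So $w_+=0$ or $w_-=0$. This is a linear relation among the forms $v_i-\theta_1z$, $i=1,2,3$.
\end{proof}

\begin{case}{\bf Example.}\label{ex-pencil}
Consider the pencil
\[
\textstyle\sum_ia_i(x_i^4-2x_j^2x_k^2)=0,\qquad a_1+a_2+a_3=0 .
\]
The two members with $a_1^2+a_1a_2+a_2^2=0$ consist of the lines $\omega x_1\pm x_2\pm\omega^2x_3=0$ and of their complex conjugates. The member with $a_i=0$ is $(x_j^2-x_k^2)(x_j^2+x_k^2+2x_i^2)$. These five curves have $27$ nodes in total, which is the degree of the discriminant. So all other members are smooth.
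\end{case}

\begin{lemma}\label{l-B}
Suppose that $\mathcal P$ has $16$ distinct base points, and has five members of the following kinds: $R$ and $K$ are unions of lines, $M_1$ and $M_2$ contain two lines each, and the fifth contains a line $T$. Then $\mathcal P$ is projectively equivalent to the pencil in Example \textup{\ref{ex-pencil}}. Moreover, $T$ is a diagonal of the quadrilateral whose pairs of opposite sides are the given lines of $M_1$ and $M_2$.
\end{lemma}

\begin{proof}
All members are reduced, and they are smooth and pairwise transversal at the base points. Choose affine coordinates in which $M_1\supset\{x=\pm1\}$ and $M_2\supset\{y=\pm1\}$. The corners $\epsilon=(\epsilon_1,\epsilon_2)$, $\epsilon_i=\pm1$, are base points. The cross ratio of the tangents to $M_1,M_2,R,K$ is the same at all base points. So the lines of $R$ and $K$ through $\epsilon$ are
\[
\epsilon_2y-1=\rho_\epsilon(\epsilon_1x-1)\quad\text{and}\quad\epsilon_2y-1=\lambda\rho_\epsilon(\epsilon_1x-1),
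\]
where $\rho_\epsilon\ne0$, and $\lambda\ne0,1$ does not depend on $\epsilon$.

We claim that $R$ contains both diagonals or neither. Arrange the base points in a table whose rows are the lines of $R$ and whose columns are the lines of $K$. Each side is the graph of a bijection from rows to columns. Adjacent sides agree in exactly one row, and opposite sides in none. Identify rows and columns with $\mathbb F_4$ so that one side is the identity. Then all four sides are even permutations, that is, affine maps. Those of $M_1$ are $i\mapsto i+c$ with $c\in\{c_1,c_2\}$. Those of $M_2$ are $i\mapsto\zeta i+c'$ with $c'\in\{c_1',c_2'\}$ and $\zeta\ne0,1$. The corresponding corner lies in the row $(c+c')/(1+\zeta)$. So either pair of opposite corners lies in one row if and only if $c_1+c_2=c_1'+c_2'$. This proves the claim, and the same holds for $K$.

Suppose that $R$ contains both diagonals. Then all $\rho_\epsilon=1$, so the polynomial $K$ is invariant under changes of signs of $x$ and $y$. For such a change $g$, the quartic $R-gR$ is divisible by $(x^2-1)(y^2-1)$ and is anti-invariant. Hence it is zero. So $\mathcal P$ is the pull-back of a pencil of conics under $(x,y)\mapsto(x^2,y^2)$. The three singular conics correspond to $R$, $M_1$, $M_2$. The line $T$ is neither an axis nor the line at infinity, because all members are reduced. If its orbit under sign changes has two elements, we get a fourth singular conic. If it has four, we get a third member which is a union of lines, and then $M_1$ contradicts Lemma \ref{l-A}(i).

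So neither $R$ nor $K$ contains a diagonal. The side $x=1$ contains two base points which are not corners. They are cut out by the lines of $R$ through $(-1,\pm1)$, and also by the lines of $K$ through these corners, in the opposite order. This means that
\[
\rho_{-+}+\lambda\rho_{--}=1=\rho_{--}+\lambda\rho_{-+}.
\]
Together with the side $x=-1$ this gives $(1+\lambda)\rho_\epsilon=1$ for all $\epsilon$. Exchanging $x$ and $y$, we get $(1+\lambda^{-1})\rho_\epsilon^{-1}=1$. So $\lambda^2+\lambda+1=0$ and $\{\rho_\epsilon,\lambda\rho_\epsilon\}=\{-\omega,-\omega^2\}$. Thus $R$ and $K$ are the two unions of lines in Example \ref{ex-pencil}, with $(x_1:x_2:x_3)=(x:y:1)$. The fifth member is the one with $a_3=0$, and $T$ is one of the lines $x=\pm y$.
\end{proof}

\section{Concluding remarks and open questions}

\begin{case}
By Theorem \ref{main}, a quintic with isolated singularities other than $M$ has at most $129$ singular points. Hirzebruch's quintic has $126$. We do not know whether $127$, $128$ or $129$ occur.
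\end{case}

\begin{case}
Is $\rk\Cl(X)\le30$ for every quintic threefold with terminal singularities, with equality only for $M$? By Lemma \ref{l-dim} this would strengthen Theorem \ref{main}. Our proof does not give it, since \eqref{eq-sum} uses the number of singular points.
\end{case}

\end{document}
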